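# The upper bound in the volume conjecture for fibered 3-manifolds and alternating links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp upper bound in the volume conjecture for the Kashaev invariant of every fibered link and every alternating link. We prove the same bound for the Turaev–Viro invariants of every fibered 3-manifold and every non-split alternating link exterior, and for the quantum Teichmüller invariants of surface diffeomorphisms.

## 1. Introduction

Baseilhac and Benedetti [BB04] built quantum field theories from cyclic quantum dilogarithms and asked for their semiclassical limit. For a link in $S^3$ with the trivial bundle, their partition function is Kashaev's invariant [BB11], so their question contains the volume conjecture.

Write $\operatorname{Vol}(M)=v_3\|M\|$, where $\|M\|$ is the Gromov norm and $v_3$ is the volume of the regular ideal tetrahedron. For hyperbolic $M$ this is the hyperbolic volume, and the following quantities are conjectured to converge to it:

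* $\frac{2\pi}{n}\log|\langle L\rangle_n|$, for $M=S^3\setminus L$ (Kashaev [Ka], Murakami–Murakami [MM]);
* $\frac{2\pi}{N}\log TV_N(M;e^{2\pi i/N})$, for odd $N$ (Chen–Yang [CY]);
* $\frac{4\pi}{N}\log|\operatorname{Tr}\Lambda_N|$, where $M$ is a mapping torus and $\Lambda_N$ is the quantum intertwiner of the monodromy (Bonahon–Wong–Yang [BWY]).

**Previous results.** The conjectures are known for special families. Kashaev's conjecture holds for the hyperbolic knots with at most seven crossings (Ekholm, Ohtsuki, Ohtsuki–Yokota; see [Oh]), for families of twist and double twist knots (Chen–Zhu, J. Murakami), and for some octahedral links (van der Veen). The Chen–Yang conjecture holds for fundamental shadow link complements [BDKY] and for various fillings and gluings [Sh, MWYY, KMW]. The figure-eight complement is treated in a sequel to [BWY], and for the invariants of [BB04] in [BA].

The known general upper bounds are not sharp. They are linear in the crossing number [GL] or in a combinatorial complexity [BDKY], or have the form $C\|M\|$ with a large universal constant $C$ [DK].

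**New results.**

**Theorem A.** *If $L\subset S^3$ is a fibered link or an alternating link, then*
$$\limsup_{n\to\infty}\frac{2\pi}{n}\log|\langle L\rangle_n|\le \operatorname{Vol}(S^3\setminus L).$$

**Theorem B.** *Let $M$ be a compact connected oriented 3-manifold that fibers over the circle, closed or not, or let $M$ be the exterior of a non-split alternating link. Then*
$$\limsup_{N\text{ odd}}\frac{2\pi}{N}\log TV_N(M;e^{2\pi i/N})\le\operatorname{Vol}(M).$$

**Theorem C.** *Let $\varphi$ be a mapping class of a punctured surface. Let $y$ be a system of shear coordinates that is periodic along a sequence of flips from $T$ to $\varphi(T)$, through triangulations without self-folded triangles. For odd $N$, take any $\varphi$-invariant irreducible representation over $y$ of the Chekhov–Fock algebra at $q=e^{2\pi i/N}$. Let $\Lambda_N$ be its intertwiner, with $|\det\Lambda_N|=1$. Then*
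$$\limsup\frac{4\pi}{N}\log|\operatorname{Tr}\Lambda_N|\le\operatorname{Vol}(M_\varphi).$$

Each bound is attained by the figure-eight knot complement. We do not prove the reverse inequalities.

**Method.** State sums on triangulations have critical points at infinity, whose volumes are not controlled by volume rigidity. We avoid them as follows. Section 2 determines the asymptotic form of a cyclic dilogarithm sum with generic parameters. Section 3 makes the parameters generic by inserting powers of cluster variables, and uses a Harnack inequality to keep the dominant critical point bounded. This estimates an operator norm. Applying the estimate to high powers of the monodromy gives the sharp constant (§4). A doubling construction handles closed manifolds and alternating links (§5). Interpolation between roots of unity then gives Theorem A (§6).

**Conventions.** Fix an integer $b\ge1$. Let $N\to\infty$ through odd integers coprime to $b$, and put
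$$a=2b,\qquad t=N/a,\qquad q=e^{\pi i/t}.$$
Thus $q$ is a primitive $N$-th root of unity. Some references use $q^{-1}$, which amounts to complex conjugation. We write $D$ for the Bloch–Wigner dilogarithm. Constants $C$ are independent of $N$.

Let $RT_N$ be the $SO(3)$ TQFT of [BHMV] at the primitive $2N$-th root of unity $A$ with $A^2=q$. The space of a union of tori has an orthonormal basis of colored cores, so $\|RT_N(M)\|$ is defined. Our main theorem is the following.

**Theorem D.** *For $M$ as in Theorem B and every $b$,*
$$\limsup\frac{2\pi}{t}\log\|RT_N(M)\|\le\operatorname{Vol}(M).$$

Theorem B is the case $b=1$, since $TV_N(M)=\|RT_N(M)\|^2$ up to a factor independent of $N$ [DKY].

## 2. Cyclic dilogarithm sums with generic parameters

This section is in the spirit of Witten's Picard–Lefschetz description of Chern–Simons theory, and of the thimble decompositions of state integrals studied by Andersen, Fantini, Kontsevich and Wheeler.

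Fix a symmetric integer $n\times n$ matrix $Q$ and complex numbers $l_j,w_j$ with $e^{w_j}=1+e^{l_j}$. The sequences
$$c_j(k)=\frac{(-qe^{l_j/N})^k}{\prod_{s=1}^k(1-e^{w_j/N}q^{2s})}$$
are $N$-periodic. For $m\in\mathbb Z^n$ put
$$\mathsf S(m)=\sum_{k\in(\mathbb Z/N)^n}q^{k^TQk+2m\cdot k}\prod_jc_j(k_j).$$

For $\mu\in\mathbb R^n$, consider the equations on $(\mathbb C\setminus\{0,1\})^n$
$$E_j(z):=\frac{e^{2\pi i\mu_j}\prod_iz_i^{Q_{ij}}}{z_j-1}=1,\qquad j=1,\dots,n.\tag{1}$$
Call $\mu$ *regular* if $E$ is a finite unramified covering, possibly empty, over a neighborhood of $(1,\dots,1)$. A morphism between complex varieties of equal dimension is such a covering over a dense Zariski open set. The unit torus is Zariski dense, so regular $\mu$ form a dense open set.

**Proposition 2.1.** *Let $\mu$ be regular, let $m_N=t\mu+O(1)$, and let $N$ stay in one class modulo $2a$. Then one of the following holds.*

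1. *For every $s\in\mathbb Z^n$ and every $C$, we have $\mathsf S(m_N+s)=O(e^{-Ct})$.*
2. *There are a nonempty set of solutions $z$ of (1), with a common value $V=\sum_jD(z_j)$, and numbers $C_{z,N}$ of modulus $e^{tV/2\pi+o(t)}$, such that for every fixed $s\in\mathbb Z^n$,*
$$\mathsf S(m_N+s)=\sum_zC_{z,N}\,(z^s+o(1)).$$

### 2.1 The integrand

We use standard properties of Faddeev's quantum dilogarithm $f=f_t$ [Fa, Oh]. It is meromorphic, its zeros and poles are real and lie outside $[0,1]$, and
$$f(x-\tfrac1{2t})=(1-e^{2\pi ix})f(x+\tfrac1{2t}),\qquad f(x)=(1+e^{2\pi itx})f(x+1).\tag{2}$$
Locally uniformly on $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$,
$$f(x)=\exp\big(\tfrac{t}{2\pi i}\operatorname{Li}_2(e^{2\pi ix})\big)\,(1+O(1/t)).\tag{3}$$
The function $h_f(x)=\frac1{2\pi}\operatorname{Im}\operatorname{Li}_2(e^{2\pi ix})$ extends continuously to $\mathbb C$. The first equation in (2), with the integrability of the logarithm, gives $|f|=e^{t(h_f+o(1))}$ locally uniformly on the closed strip $0\le\operatorname{Re}x\le1$.

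Put $\omega_j=\frac12+\frac{w_j}{2\pi ia}$ and $\sigma_j=\frac12+\frac{l_j}{2\pi ia}-(Q\omega)_j$, and define
$$\mathcal F_m(x)=\exp\Big(\pi it\big(x^TQx+\textstyle\sum_jx_j\big)+2\pi i(m+\sigma)\cdot x\Big)\prod_jf(x_j).$$
Call the points $(k+\omega)/t$, for $k\in\mathbb Z^n$, *sample points*. For $m=t\mu+O(1)$, equation (2) gives
$$\mathsf S(m)=\lambda_m\sum_{k\bmod N}\mathcal F_m\big((k+\omega)/t\big),\qquad|\lambda_m|=e^{o(t)},\qquad\lambda_{m+s}/\lambda_m\to1.\tag{4}$$

Let $Z_j=e^{2\pi itx_j}$ and $R=\mathbb C(Z_1)\otimes\dots\otimes\mathbb C(Z_n)$. By (2), translation by $\mathbb Z^n$ acts on the functions $r(Z)\mathcal F_m$, for $r\in R$. The induced action on $R$ is independent of $m$. It is also independent of $N$, because $e^{\pi it}$ is constant.

For $\nu\in\mathbb Z$, let $g_\nu$ be the rational function with $f(x-\nu)=g_\nu(Z)f(x)$. Put
$$R_x=\mathbb C(Z)\quad(x\notin\mathbb R),\qquad R_x=g_{\lfloor x\rfloor}\,\mathbb C[Z^{\pm1}]\quad(x\in\mathbb R).$$
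Call $r\in R$ *admissible* at $x\in\mathbb C^n$ if $r\in\bigotimes_jR_{x_j}$. Each $g_{\nu+1}/g_\nu$ is a polynomial. So admissibility is an open condition, and it is preserved when any $\operatorname{Re}x_j$ decreases.

For a nonzero Laurent polynomial $r$, let $v_x(r)$ be the maximum of $-2\pi k\cdot\operatorname{Im}x$ over its monomials $Z^k$. Extend this by $v_x(r/r')=v_x(r)-v_x(r')$. The *level* of $r$ is the continuous function
$$h_r(x)=v_x(r)+\operatorname{Re}\Big(\pi i\big(x^TQx+\textstyle\sum_jx_j\big)+2\pi i\mu\cdot x\Big)+\sum_jh_f(x_j).$$

If $r$ is admissible on a compact set, then $r\mathcal F_m$ is holomorphic near that set for large $N$, and on it
$$|r\mathcal F_m|\le e^{t(h_r+o(1))}.\tag{5}$$
This follows from the estimates for $f$, applied to $f(x_j-\nu)$. Equality holds at generic points, so levels are compatible with translations. For every $r$,
$$\partial h_r/\partial\operatorname{Re}x_j=\log|E_j(z)|,\qquad z=e^{2\pi ix}.\tag{6}$$

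A *chain* is a finite sum $\sum\Delta\otimes r$, linear in $r$, where $\Delta$ is a smooth singular simplex in $\mathbb C^n$ and $r$ is admissible on $\Delta$. We work modulo translations and degenerate simplices, so chains lie on $X=\mathbb C^n/\mathbb Z^n$. A chain has *level below* a function $c$ if $h_r<c$ on each of its simplices.

The *period* of an $n$-chain is $I_m=\sum\int_\Delta r\mathcal F_m\,dx$. On any given boundary it vanishes for large $N$.

**Lemma 2.2.** *There is an $n$-cycle $\eta$, independent of $N$ and $m$, such that $I_m(\eta)$ is $t^{-n}$ times the sum in (4).*

*Proof.* Choose $\vartheta\in(0,1)$ so that, for every $N$, no coordinate of a sample point has real part in $\vartheta+\mathbb Z$. In each variable take the rectangle $\square=[\vartheta,\vartheta+a]+i[-1,1]$, with its vertical sides identified by translation. Allow the following coefficients:

* $g_a\mathbb C[Z^{\pm1}]$ on $\square$;
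* $\mathbb C[Z^{\pm1}]$ on the left side;
* $\mathbb C(Z)$ on the horizontal sides and the vertices.

Products of these cells form a complex of admissible chains modulo $a\mathbb Z^n$. It is a complex of $\mathbb C[Z_1^{\pm1},\dots,Z_n^{\pm1}]$-modules, since $Z_j$ has period $a$.

Put $Z_j^0=e^{2\pi i\omega_j}$ and $u_j=Z_j-Z_j^0$. Each $u_i$ acts injectively modulo $(u_1,\dots,u_{i-1})$. Also $g_a(Z_j^0)\ne0$, because $e^{w_j}\neq1$.

Let $\eta_n$ be $\square^n$ with coefficient $\prod_jg_a(Z_j)/g_a(Z_j^0)$. It is a cycle modulo $(u_1,\dots,u_n)$. Indeed, $u_j$ is invertible on horizontal sides, and the vertical sides cancel because the summand in (4) is periodic. Define successively
$$\partial\eta_i\equiv u_i\eta_{i-1}\pmod{u_1,\dots,u_{i-1}}.$$
Then $\eta_i$ is an $(n+i)$-cycle modulo $(u_1,\dots,u_i)$.

Define $I^{(i)}$ on cells $\square^i\times(\text{product of edges})$ by summing over sample points in the first $i$ variables and integrating in the others. Let it vanish on all other cells. The residue theorem in the $i$-th variable, and Cauchy's theorem in the later ones, give
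$$I^{(i-1)}(\eta_{i-1})=\pm(tZ_i^0)^{-1}I^{(i)}(\eta_i).$$
Since $I^{(n)}(\eta_n)$ is the sum in (4), a constant multiple of $\eta_0$, triangulated, is the required cycle. ∎

### 2.2 Lowering the level

The *walls* are the sets $\{x_j\in\mathbb Z\}$. Take a ball missing the walls. Choose $\nu_j$ so that its $j$-th projection meets $\mathbb R$ only within $(\nu_j,\nu_j+1)$. The *branches* on the ball are the coefficients $Z^k\prod_jg_{\nu_j}(Z_j)$, for $k\in\mathbb Z^n$. Their levels are $h_k=\operatorname{Re}\phi_k$, where
$$\phi_k=\pi i\big(x^TQx+\textstyle\sum_jx_j\big)+2\pi i(\mu+k)\cdot x+\frac1{2\pi i}\sum_j\operatorname{Li}_2(e^{2\pi i(x_j-\nu_j)}).$$

We have $\exp(\partial_j\phi_k)=E_j$. So at each solution of (1) exactly one branch is critical, and the critical point is nondegenerate because $\mu$ is regular. Differentiation gives
$$h_k-\sum_j\operatorname{Im}x_j\,\frac{\partial h_k}{\partial\operatorname{Im}x_j}=\frac1{2\pi}\sum_jD(z_j).$$
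Thus the critical level is $\frac1{2\pi}\sum_jD(z_j)$.

Fix a constant $c_0$. For a smooth function $c\ge c_0$ on $X$, a *$c$-cycle* is an $n$-chain of level below $c$ whose boundary has level below $c_0$. Two chains are *equivalent* if, after subdivision, they differ by a boundary and a chain of level below $c_0$. By (5), their periods then differ by $O(e^{tc_0})$.

**Lemma 2.3.** *Let $\kappa>0$, let $B$ be a small ball, and let $\chi:X\to[0,1]$ be smooth with compact support in $B$. Suppose that one of the following holds.*

(a) *For some $j$, we have $\log|E_j|>2\kappa$ on $B$.*

(b) *The closed ball $2\bar B$ misses the walls, and $|\nabla h_k|>2\kappa$ on $B$ for every branch.*

*Then there is $\delta>0$ with the following property. If $|\nabla c|\le\kappa$, $0\le\delta'\le\delta$ and $c-\delta'\chi\ge c_0$, then every $c$-cycle is equivalent to a $(c-\delta'\chi)$-cycle. In (b), one branch may be exempted from both the hypothesis and the lowering.*

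*Proof.* Take a bump function $\psi$ supported in $B$ and equal to $1$ on the $\varrho$-neighborhood of $\operatorname{supp}\chi$, where $0<\varrho\le1$.

In case (a), apply the time-one flow of $-\psi\,\partial/\partial\operatorname{Re}x_j$. It preserves admissibility. By (6) it increases neither $h_r$ nor $h_r-c$. On a trajectory ending in $\operatorname{supp}\chi$, it lowers $h_r-c$ by at least $\kappa\varrho$. The track of the boundary stays below level $c_0$, so the new chain is equivalent to the old one. Take $\delta=\kappa\varrho$.

In case (b), subdivide so that every simplex meeting $\bar B$ lies in $2B$. Consider such a simplex, with coefficient $r$. If it meets $\{x_j\in\mathbb R\}$, then $r/\prod_i g_{\nu_i}$ is a Laurent polynomial in $Z_j$. Otherwise $\operatorname{Im}x_j$ is bounded away from zero on the simplex, and we expand in increasing or decreasing powers of $Z_j$ according to its sign. A sufficiently distant tail has level below $c_0$, and we discard it.

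This part of the chain is now a finite sum of chains $\eta_k$, each carried by one branch. The level of a linear combination of branches is the maximum of their levels. So the simplices of $\partial\eta_k$ that meet $\bar B$ have level below $c_0$. Move each $\eta_k$ by the flow of $-\psi\nabla h_k/|\nabla h_k|$, and argue as in (a). ∎

*Proof of Proposition 2.1.* Suppose that alternative 1 fails. Choose $c_0$ smaller than $\limsup t^{-1}\log|\mathsf S(m_N+s)|$ for some $s$. Let $c_*$ be the infimum of the constants $c$ for which $\eta$ is equivalent to a $c$-cycle. By (4), (5) and Lemma 2.2, $c_*>c_0$.

Choose small disjoint balls $B_z$ around the solutions of (1), on which all noncritical branches have gradient at least $1$. Call $z$ *top* if its critical level is $c_*$. For the other solutions, arrange that the level of the critical branch stays away from $c_*$ on $2\bar B_z$.

The map $E$ is proper over a neighborhood of $(1,\dots,1)$. Hence there is $\kappa\in(0,\frac12)$ such that all branches have $|\nabla h_k|>2\kappa$ off the walls and outside $\bigcup\frac13B_z$.

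Take $\delta>0$ small, and replace $\eta$ by an equivalent $(c_*+\delta)$-cycle. Choose smooth functions $c_1\le c_2$, with values in $[c_*-\delta,c_*+\delta]$ and gradients at most $\kappa/2$, as follows.

* The function $c_1$ equals $c_*+\delta$ on $\frac12B_z$ for each top $z$. It equals $c_*-\delta$ outside the corresponding balls $\frac23B_z$.
* The function $c_2$ equals $c_*+\delta$ on the support of $\eta$ and on all the $B_z$. It equals $c_*-\delta$ outside a compact set.

Then $\eta$ is a $c_2$-cycle. Cover the compact support of $c_2-c_1$ by finitely many balls to which Lemma 2.3 applies. Near a wall, (a) holds. Elsewhere (b) holds, provided we exempt the critical branch near each solution that is not top. That branch either lies below $c_*-\delta$, or lies above $c_*+\delta$ and does not occur.

Write $c_2-c_1=\sum\chi_i$, subordinate to this cover. For a large integer $J$, subtract the functions $\chi_i/J$ in turn, and repeat $J$ times. All intermediate gradients are at most $\kappa$. So Lemma 2.3 turns $\eta$ into a $c_1$-cycle.

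Apply the lemma once more to the noncritical branches in each top ball. Now $\eta$ is the sum of a chain of level below $c_*-\delta$ and chains $\eta_z$ in the top balls, each carried by the critical branch $h$. Each $\eta_z$ is a relative cycle of $(B_z,B_z\cap\{h<c_*\})$. By the Morse lemma it is homologous to a multiple $a_z\Delta_z$ of the descending $n$-disc.

Thus $\eta$ is equivalent to $\sum a_z\Delta_z$ plus a chain of level below $c_*$. By compactness, the latter has level below a constant smaller than $c_*$. The definition of $c_*$ therefore forces some $a_z\neq0$.

On $\Delta_z$, the integrand for $m_N+s$ is
$$e^{t\phi_k}\,e^{2\pi i(m_N-t\mu+\sigma+s)\cdot x}\,(1+O(1/t)).$$
Laplace's method and (4) give alternative 2. ∎

## 3. The norm of a sequence of quantum flips

Let $S$ be an oriented punctured surface with $\chi(S)<0$. We exclude the thrice-punctured sphere, for which Theorem C is trivial. All ideal triangulations are without self-folded triangles.

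Let $\Gamma$ be the lattice spanned by the edges $e_i$ of a triangulation, with its usual skew form. The Chekhov–Fock algebra $\mathbb T$ has basis $X^\alpha$, for $\alpha\in\Gamma$, with
$$X^\alpha X^{\alpha'}=q^{\langle\alpha,\alpha'\rangle}X^{\alpha+\alpha'}.$$
The flip at $\gamma=e_k$ replaces $e_k$ by $-e_k$, and each other $e_i$ by $e_i+\max(\langle e_i,e_k\rangle,0)e_k$. Its quantum coordinate change [FG] is
$$\theta_\gamma(X^\alpha)=X^\alpha\prod_{s=1}^{\langle\gamma,\alpha\rangle}(1+q^{2s-1}X^\gamma),\tag{7}$$
with the usual convention for a negative upper limit.

Fix a sequence of flips at $\gamma_1,\dots,\gamma_n$, and put $\Theta_j=\theta_{\gamma_1}\cdots\theta_{\gamma_j}$. An *orbit* is a sequence $y^{(0)},\dots,y^{(n)}\in\operatorname{Hom}(\Gamma,\mathbb C^*)$ with
$$y_j:=y^{(j-1)}(\gamma_j)\ne-1,\qquad y^{(j)}(\alpha)=y^{(j-1)}(\alpha)(1+y_j)^{\langle\gamma_j,\alpha\rangle}.$$
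These are the successive shear coordinates of a pleated surface. Put
$$\mathcal V=\sup_{\text{orbits}}\Big|\sum_jD(1+y_j)\Big|.$$

Let $\mathbb T_y=\mathbb T/(X^{N\alpha}-y(\alpha))$. For $y=1$ this is a $C^*$-algebra $\mathcal A$ with a unitary basis $U^\alpha$, for $\alpha\in\Gamma/N\Gamma$. If $y=e^\ell$ with $\ell$ linear, then $\pi_\ell(X^\alpha)=e^{\ell(\alpha)/N}U^\alpha$ identifies $\mathbb T_y$ with $\mathcal A$. The resulting $C^*$-structure on $\mathbb T_y$ does not depend on $\ell$. Along an orbit, $\Theta_n$ induces an algebra isomorphism $\mathbb T_{y^{(n)}}\to\mathbb T_{y^{(0)}}$.

**Theorem 3.1.** *Fix an orbit. Let $\rho$ and $\rho'$ be irreducible $*$-representations of $\mathbb T_{y^{(0)}}$ and $\mathbb T_{y^{(n)}}$. Suppose that $\rho\circ\Theta_n=\Lambda\rho'\Lambda^{-1}$ and $|\det\Lambda|=1$. Then, uniformly in $\rho$ and $\rho'$,*
$$\|\Lambda^{\pm1}\|\le e^{t\mathcal V/2\pi+o(t)}.$$

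The reversed sequence of flips has the same $\mathcal V$, so it suffices to treat $\Lambda$.

**Step 1: a formula for the intertwiner.** Embed $\Gamma$ in $\hat\Gamma=\Gamma\oplus\Gamma^*$, with the unimodular form
$$\langle(\alpha,\xi),(\alpha',\xi')\rangle=\langle\alpha,\alpha'\rangle+\xi'(\alpha)-\xi(\alpha').$$
Let $d$ be the rank of $\hat\Gamma$. Extend $\mathbb T$, $\mathcal A$ and the orbit to $\hat\Gamma$.

Write $y^{(0)}=e^{\ell_0}$ and $1+y_j=e^{w_j}$. Put $\ell_j=\ell_{j-1}+w_j\langle\gamma_j,\cdot\rangle$, $l_j=\ell_{j-1}(\gamma_j)$ and $\pi_j=\pi_{\ell_j}$. With $c_j$ as in §2, define
$$\Phi_j=\sum_{k\bmod N}c_j(k)U^{k\gamma_j}.$$
As a function of $Y=\pi_{j-1}(X^{\gamma_j})$, this satisfies $\Phi_j(q^2Y)=e^{-w_j/N}(1+qY)\Phi_j(Y)$. Hence $\Phi_j$ is invertible, and
$$\pi_{j-1}\circ\theta_{\gamma_j}=\Phi_j\,\pi_j\,\Phi_j^{-1}.\tag{8}$$

Put $Y_0=e^{l_j/N}$. Riemann sums give, uniformly in $k$,
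$$|c_j(k)|=e^{tD(q^{2k})/2\pi+o(t)},\qquad|\Phi_j(q^{2k}Y_0)|=|\Phi_j(Y_0)|\,e^{-tD(-q^{2k})/2\pi+o(t)}.$$
By Parseval's identity, $|\Phi_j(Y_0)|=e^{o(t)}$. Since $D$ has mean zero on the unit circle, the geometric mean of the values $|\Phi_j(q^{2k}Y_0)|$ is $e^{o(t)}$.

Some edge pairs with $\gamma_j$ to $\pm1$ or $\pm2$, so the $N$ eigenvalues of $Y$ have equal multiplicity in $\rho$. By Schur's lemma, $\Lambda$ is therefore the image of
$$\Phi=\Phi_1\cdots\Phi_n$$
up to a unitary and a scalar of modulus $e^{o(t)}$. It remains to bound the coefficients of $\Phi$.

**Step 2: inserting cluster variables.** We use the quantum Laurent phenomenon [BZ] in the following form. Suppose that $\delta\in\hat\Gamma$ satisfies $\langle\delta,e\rangle\ge0$ for all basis vectors $e$ of the $j$-th triangulation. Then $\theta_{\gamma_i}\cdots\theta_{\gamma_j}(X^\delta)$ is a Laurent polynomial over $\mathbb Z[q^{\pm1}]$ for every $i\le j$. Indeed, such an $X^\delta$ is a cluster monomial, with $\Gamma^\perp$ as the lattice of frozen monomials.

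Choose such a vector $\delta_j$ for the $(j-1)$-st triangulation, with $\langle\delta_j,\gamma_j\rangle=1$. Put $P_j=\pi_0\Theta_{j-1}(X^{\delta_j})$. By (8), for $p\in\mathbb N^n$,
$$P_1^{p_1}\cdots P_n^{p_n}\Phi=\pi_0(X^{p_1\delta_1})\Phi_1\cdots\pi_{n-1}(X^{p_n\delta_n})\Phi_n.\tag{9}$$

Let $\beta$ be an integer bilinear form on $\hat\Gamma$ with $\beta(\alpha,\alpha')-\beta(\alpha',\alpha)=\langle\alpha,\alpha'\rangle$. For $x\in\hat\Gamma^*\cong\mathbb Z^d$, define a linear functional by $\tau_x(U^\alpha)=q^{\beta(\alpha,\alpha)+2x(\alpha)}$. Then
$$\tau_x(U^{\alpha_1}\cdots U^{\alpha_r})=q^{\sum_i\beta(\alpha_i,\alpha_i)+2\sum_{i<j}\beta(\alpha_i,\alpha_j)+2\sum_ix(\alpha_i)}.\tag{10}$$
Let $K_p(x)$ be the value of $\tau_x$ on (9). By Fourier inversion, it suffices to prove
$$G:=\limsup t^{-1}\log\max_x|K_0(x)|\le\mathcal V/2\pi.\tag{11}$$

Let $Q$ be the symmetric matrix with $Q_{ij}=\beta(\gamma_i,\gamma_j)$ for $i\le j$. For $|p|\le N$, equation (10) shows that $|K_p(x)|$ and $|\mathsf S(m(x,p))|$ agree up to bounded factors, where
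$$m_j(x,p)=x(\gamma_j)+\sum_{i\le j}p_i\beta(\delta_i,\gamma_j)+\sum_{i>j}p_i\beta(\gamma_j,\delta_i).$$
The linear map $m:\mathbb Z^d\oplus\mathbb Z^n\to\mathbb Z^n$ is onto. To see this, take $x=-\sum_ip_i\beta(\cdot,\delta_i)$. Then $m_j=\sum_{i\le j}p_i\langle\delta_i,\gamma_j\rangle$, which is unitriangular in $p$.

Suppose that $z$ solves (1) with $\mu=m(\xi,0)$, where $\xi\in\mathbb R^d$. Then
$$y^{(j)}(\alpha)=e^{2\pi i\xi(\alpha)}\prod_{i\le j}z_i^{\beta(\gamma_i,\alpha)}\prod_{i>j}z_i^{\beta(\alpha,\gamma_i)}$$
is an orbit with $1+y_j=z_j$. Hence such a solution satisfies
$$\sum_jD(z_j)\le\mathcal V.\tag{12}$$

**Step 3: difference equations.** On functions of $x\in\mathbb Z^d$, let $u^\delta$ be multiplication by $q^{2x(\delta)}$, and let $v^s$ be the shift by $s$. A *difference operator* is a sum $\sum r_{\delta,s}u^\delta v^s$ over a fixed finite set, with $r_{\delta,s}=r^\circ_{\delta,s}+O(1/N)$. Its *symbol* is the commutative Laurent polynomial with coefficients $r^\circ_{\delta,s}$. The symbol of a product is the product of the symbols.

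By (10), left and right multiplication by $U^\delta$ act as difference operators with symbols
$$X_L^\delta=u^\delta v^{\beta(\delta,\cdot)},\qquad X_R^\delta=u^\delta v^{\beta(\cdot,\delta)}.$$
By unimodularity, $(u,v)\mapsto(X_L,X_R)$ is an isomorphism of tori. We regard the $P_j$ as difference operators, so that $K_p=P_1^{p_1}\cdots P_n^{p_n}K_0$.

Let $\delta$ run through a basis of $\hat\Gamma$ for which each $\Theta_n(X^\delta)$ is a Laurent polynomial. The identities $\Phi\,\pi_n(X^\delta)=\pi_0\Theta_n(X^\delta)\,\Phi$ give difference equations $L_\delta K_0=0$. Their symbols define the graph $\mathcal L$ of a map $X_L\mapsto X_R$ over an open subset of the $X_L$-torus. In particular, the quotient ring $\mathbb C[\mathcal L]$ is a domain of dimension $d$.

We can choose $\beta$ so that $u:\mathcal L\to(\mathbb C^*)^d$ is finite. By Bergman's theorem [Be], the limiting directions of $(\log|u|,\log|v|)$ on $\mathcal L$ lie in finitely many $d$-dimensional subspaces. Adding a symmetric form $B$ to $\beta$ replaces $\log|u|$ by $\log|u|-B\log|v|$. A fixed direction is killed by a set of $B$ of codimension at least $d$, and the directions form a set of dimension at most $d-1$. So some integer $B$ kills none of them. For this choice $u$ is proper, hence finite.

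Finiteness gives two kinds of identities in $\mathbb C[\mathcal L]$:
$$1=\sum_{r=1}^{r_0}a_{i,r}^\pm(u)\,v_i^{\pm r}\quad(1\le i\le d),\qquad\Delta(u)=H_j(u,v)\,P_j^\circ\quad(1\le j\le n).\tag{13}$$
Here $\Delta$ is a nonzero Laurent polynomial and $P_j^\circ$ is the symbol of $P_j$. The first identities express the integrality of $v_i^{\mp1}$. The second hold because $P_j^\circ$ is a nonzero integral element of a domain. Each identity lifts to difference operators, with extra terms $\sum_\delta R_\delta L_\delta$ and an error with coefficients $O(1/N)$.

**Step 4: a Harnack inequality.** For periodic $K$, put
$$\|K\|_x=\max_{x'}e^{-C_0|x'-x|}|K(x')|,$$
where $|\cdot|$ is the $\ell^1$ norm. Choose $C_0>0$ so that $e^{-C_0}\sum_r|a_{i,r}^\pm|\le\frac12$ on the unit torus. Difference operators are bounded in these norms, uniformly in $x$ and $N$.

If the maximum is attained at a point $x'$ with $|x'_i-x_i|\ge r_0$ for some $i$, apply the first identity in (13) at $x'$, with shifts towards $x$. In every case we obtain, for large $N$,
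$$\|K\|_x\le C\max_{|s|_\infty<r_0}|K(x+s)|+C\sum_\delta\|L_\delta K\|_x.\tag{14}$$

Fix $\xi_0\in\mathbb R^d$ with $\Delta(e^{2\pi i\xi_0})\neq0$, and let $x/t$ lie in a small neighborhood of $\xi_0$. The second identity in (13), combined with (14), gives
$$\|K\|_x\le C_1\Big(\|P_jK\|_x+\sum_\delta\|L_\delta K\|_x\Big).\tag{15}$$

We claim that there is $\epsilon_0>0$ such that, for these $x$ and all $|p|\le\epsilon_0t$,
$$\frac1{2C_1}\|K_p\|_x\le\|K_{p+e_j}\|_x\le C\|K_p\|_x,\qquad\|K_p\|_x\le C\max_{|s|_\infty<r_0}|K_p(x+s)|.\tag{16}$$

To prove this, we use the identity
$$P^kR=\sum_i\binom ki(\operatorname{ad}_P^iR)\,P^{k-i}.$$
The commutator of monomials of degrees $d_1,d_2$ is a monomial times $O(d_1d_2/N)$. So an $r$-fold commutator of a fixed difference operator with the $P_j$ has norm at most $C(C/N)^rr!$.

Move $L_\delta$ to the left in $P_1^{p_1}\cdots P_n^{p_n}L_\delta K_0=0$. Likewise, move one factor $P_j$ to the left in $K_{p+e_j}$. This gives
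$$\|L_\delta K_p\|_x+\|K_{p+e_j}-P_jK_p\|_x\le C\sum_{0\ne i\le p}\binom pi\Big(\frac CN\Big)^{|i|}|i|!\,\|K_{p-i}\|_x.$$

By induction on $|p|$, we have $\|K_{p-i}\|_x\le(2C_1)^{|i|}\|K_p\|_x$. Also $r!\sum_{|i|=r}\binom pi\le|p|^r$. So for small $\epsilon_0$, the right side is at most $C\epsilon_0\|K_p\|_x$. Inserting this into (14) and (15) closes the induction and proves (16).

**Step 5: conclusion.** We may assume $G>-\infty$. Pass to a subsequence of $N$ that realizes $G$ and lies in one class modulo $2a$. We may also assume that the maximum of $|K_0|$ is attained at points $t\xi_*+o(t)$.

Choose $\xi_0$ as in Step 4, close to $\xi_*$. Then choose $(\xi,\epsilon)$ close to $(\xi_0,0)$, with all $\epsilon_j>0$, such that $\mu=m(\xi,\epsilon)$ is regular. This is possible because $m$ is onto. Put
$$x_N=\lfloor t\xi\rfloor,\qquad p_N=\lfloor t\epsilon\rfloor,\qquad m_N=m(x_N,p_N),\qquad W_N=\|K_{p_N}\|_{x_N}.$$
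By (16) and the definition of the norms, there is a fixed finite set $\Omega\subset\mathbb Z^n$ such that
$$e^{t(G-C_0|\xi-\xi_*|-C|\epsilon|)-o(t)}\le W_N\le C\max_{s\in\Omega}|\mathsf S(m_N+s)|.\tag{17}$$
Since $m$ is onto, we also have, for each fixed $s\in\mathbb Z^n$ and large $N$,
$$|\mathsf S(m_N+s)|\le Ce^{C_2|s|}W_N.\tag{18}$$
The constants may depend on $\xi_0$, but not on $(\xi,\epsilon)$.

By (17), alternative 2 of Proposition 2.1 holds, with
$$V/2\pi\ge G-C_0|\xi-\xi_*|-C|\epsilon|.$$
Along a further subsequence, one solution $z$ has the largest $|C_{z,N}|$, and the ratios $C_{z',N}/C_{z,N}$ converge to limits $b_{z'}$. Then (17) and (18) give
$$\Big|\sum_{z'}b_{z'}z'^s\Big|\le C'e^{C_2|s|}\qquad\text{for all }s\in\mathbb Z^n.$$
Apply a polynomial in the shifts of $s$ that vanishes at every $z'\ne z$ but not at $z$. This gives $|z^s|\le C''e^{C_2|s|}$, so $\big|\log|z_j|\big|\le C_2$ for every $j$.

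By (1), $z$ therefore stays in a compact subset of $(\mathbb C\setminus\{0,1\})^n$ as $(\xi,\epsilon)\to(\xi_0,0)$. A limit point solves (1) for $\mu=m(\xi_0,0)$. Now (12) gives
$$G-C_0|\xi_0-\xi_*|\le\mathcal V/2\pi.$$
The constant $C_0$ does not depend on $\xi_0$. Letting $\xi_0\to\xi_*$ proves (11), and with it Theorem 3.1. ∎

## 4. Mapping classes

Fix a sequence of flips from $T$ to $\varphi(T)$. Let $\mathcal V_k$ be the quantity $\mathcal V$ for its $k$-fold repetition, which runs from $T$ to $\varphi^k(T)$.

**Lemma 4.1.** $\limsup_k\mathcal V_k/k\le\operatorname{Vol}(M_\varphi)$.

*Proof.* Let $\Pi$ be the set of lifts of the punctures to the universal cover. The group $\pi_1M_\varphi$ acts on the complex $C_*(\Pi)$ of alternating real chains.

Choose an equivariant map from the points of $\widetilde M_\varphi$ to $\Pi$ that sends each boundary component to its puncture. In positive degrees, it induces a norm-nonincreasing chain map from $C_*(M_\varphi,\partial M_\varphi)$ to the coinvariants of $C_*(\Pi)$.

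The sum $c$ of the tetrahedra of the flips represents the image of the fundamental class. Indeed, after inserting cancelling pairs of flips if necessary, these tetrahedra form a layered ideal triangulation.

Given $\epsilon>0$, the cycle $c$ is thus homologous to a cycle $c'$ with $|c'|_1\le\|M_\varphi\|+\epsilon$. Lift both to the $\pi_1S$-coinvariants, on which $\varphi$ acts. There
$$c=c'+\partial c''+(1-\varphi)e$$
for some finite chains $c''$ and $e$.

An orbit determines a map $\Pi\to\mathbb{CP}^1$ that is equivariant for a representation of $\pi_1S$. The signed volume of ideal tetrahedra pulls back to a $\pi_1S$-invariant cocycle bounded by $v_3$. Its value on $\sum_{i<k}\varphi^ic$ is $\pm\sum_jD(1+y_j)$. Therefore
$$\mathcal V_k\le kv_3(\|M_\varphi\|+\epsilon)+2v_3|e|_1.\qquad∎$$

Suppose that the orbit of $y$ is periodic. The identification of $T$ with $\varphi(T)$ gives a $*$-isomorphism $\mathbb T_y\to\mathbb T_{y^{(n)}}$. Composing it with $\Theta_n$ gives an automorphism $\varphi_*$ of $\mathbb T_y$. Write $\operatorname{sr}$ for spectral radius.

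*Proof of Theorem C.* We may take the representation to be a $*$-representation. Theorem 3.1 applies to $\Lambda_N^k$ for each fixed $k$. Hence
$$\operatorname{sr}(\Lambda_N)\le\|\Lambda_N^k\|^{1/k}\le e^{t\mathcal V_k/2\pi k+o(t)}.$$
Apply Lemma 4.1, and note that the dimension is polynomial in $N$. ∎

On each simple factor of $\mathbb T_y$, the map $\varphi_*^k$ is conjugation by an operator as in Theorem 3.1. So the same argument gives
$$\operatorname{sr}(\varphi_*)\le e^{t\operatorname{Vol}(M_\varphi)/\pi+o(t)}.\tag{19}$$

**Theorem 4.2.** *Let $\Sigma$ be a compact connected oriented surface with nonempty boundary and $\chi(\Sigma)<0$. Let $\varphi$ fix a neighborhood of $\partial\Sigma$. Let $\rho_{N,c}(\varphi)$ be its action on the $RT_N$-space of $\Sigma$ with boundary colors $c$. Then*
$$\max_c\operatorname{sr}\rho_{N,c}(\varphi)\le e^{t\operatorname{Vol}(M_\varphi)/2\pi+o(t)}.$$

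*Proof.* We find the conjugation action of $\rho_{N,c}(\varphi)$ inside $\varphi_*$, for a suitable $y$.

**A periodic orbit with trivial holonomy.** Consider systems of disjoint bands (thickened essential proper arcs) that cut $\Sigma$ into discs. Start with the bands of an ideal triangulation. We can pass from this system to its image under $\varphi$ by adding or removing one band at a time. Indeed, flips can be realized in this way, and so can isotopies, by repeatedly replacing a band with a nearby disjoint parallel one.

Take as vertices the corners of all the bands that occur. In each system, the bands and the complementary discs are embedded polygons. Triangulate them, and cap each boundary circle of $\Sigma$ with a cone. Let $S$ be the resulting closed surface, punctured at all vertices.

Any two triangulations of a polygon are related by flips. So we obtain a sequence of flips of $S$ from $T$ to $\varphi(T)$ in which no edge is a loop. Assign distinct points of $\mathbb{CP}^1$ to the punctures. Their cross-ratios give a periodic orbit $y$ with trivial holonomy.

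The mapping torus for $S$ is obtained from that for $\Sigma$ by attaching Seifert pieces along tori. It therefore has the same volume.

**The skein algebra.** Let $\mathcal S$ be the Kauffman bracket skein algebra of $S$ at $A$. We use the following facts.

* The coordinate ring $\mathcal Z$ of the $SL_2$-character variety is a normal domain. It embeds in the center of $\mathcal S$, with $-\operatorname{tr}\gamma\mapsto T_N(\gamma)$ for simple curves $\gamma$, where $T_N$ is the Chebyshev polynomial [BW16].
* The algebra $\mathcal S$ is a finitely generated $\mathcal Z$-module of rank $N^{-3\chi(S)}=N^{\operatorname{rk}\Gamma}$ [FK].
* The quantum trace embeds $\mathcal S$ in the quantum torus $\mathbb T'$ of the balanced lattice $\Gamma'\supset\Gamma$, where $\Gamma'/\Gamma=H_1(S;\mathbb Z/2)$. It is compatible with the flips (7). The leading exponents of multicurves generate $\Gamma'$ [BW11].
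* The quantum trace maps $\mathcal Z$ into the central subalgebra $\mathcal Z'$ spanned by the $X^{N\alpha}$, for $\alpha\in\Gamma'$, by the classical trace formulas. The extensions of $y$ to $\mathcal Z'$ correspond to the $SL_2$-lifts of its holonomy [BW16, BW17].

Take the unique extension of $y$ that gives the trivial character. Let $\mathfrak m\subset\mathcal Z$ be the maximal ideal of that character. By uniqueness, the extension is $\varphi$-invariant. Since $N$ is odd, the corresponding quotient of $\mathbb T'$ is $\mathbb T_y$. We obtain a $\varphi$-equivariant homomorphism $\mathcal S\to\mathbb T_y$. Let $J$ be its kernel.

We claim that every $s\in J$ is nilpotent modulo $\mathfrak m\mathcal S$. Choose multicurves whose leading exponents represent the classes of $\Gamma'/N\Gamma'$. They are linearly independent over $\mathcal Z'$. By the rank formula, after passing to fraction fields they form a basis both of $\mathbb T'$ over $\mathcal Z'$ and of $\mathcal S$ over $\mathcal Z$.

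So left multiplication by $s$ has the same characteristic polynomial on both. Its coefficients are integral over $\mathcal Z$, hence lie in $\mathcal Z$. Since $s$ vanishes in $\mathbb T_y$, the nonleading coefficients lie in $\mathfrak m$. The Cayley–Hamilton theorem proves the claim.

**The TQFT representation.** Place the colors $c$ at the cone points. Then $\mathcal S$ acts on the $RT_N$-space. The curve operators are self-adjoint for its nondegenerate Hermitian form. The curves of a pants decomposition have one-dimensional, non-isotropic joint eigenspaces [BHMV]. The space is therefore an orthogonal sum of simple $\mathcal S$-modules $W$. Each $W$ is preserved by $\rho_{N,c}(\varphi)$, because Dehn twists act by polynomials in curve operators.

Every simple curve acts diagonalizably, with eigenvalues of the form $-q^i-q^{-i}$. So $T_N(\gamma)$ acts as $-2$. Simple curves generate $\mathcal Z$, so $\mathfrak m$ acts as zero.

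The map $\mathcal S\to\operatorname{End}W$ is onto. By the claim, it sends $J$ to a nil ideal, which must be zero. Thus $\operatorname{End}W$ is a $\varphi$-equivariant subquotient of $\mathbb T_y$.

By (19), every ratio of eigenvalues of $\rho_{N,c}(\varphi)|_W$ has modulus at most $e^{t\operatorname{Vol}(M_\varphi)/\pi+o(t)}$. This operator preserves a nondegenerate Hermitian form, so its spectrum is invariant under $\lambda\mapsto1/\bar\lambda$. The largest ratio is therefore the square of the spectral radius. ∎

**Corollary 4.3.** *Theorem D holds for fibered $M$ with nonempty boundary.*

*Proof.* Fill $\partial M$ along the boundary slopes of the fiber, and color the cores. This expresses the coordinates of $RT_N(M)$, up to phases, as traces of the monodromy. The number of coordinates and the dimensions of the spaces are polynomial in $N$.

A power of the monodromy is isotopic to a map fixing a neighborhood of the boundary, and volume is multiplicative under finite covers. So Theorem 4.2 applies. For a disc or annulus fiber, the traces have modulus at most $1$. ∎

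## 5. Closed manifolds and alternating links

The construction in this section is suggested by Agol's work on virtual fibering [Ag].

Let $M$ have empty or toroidal boundary. Let $F\subset M$ be a connected oriented nonseparating surface, not a sphere or a torus, that meets each boundary torus in one essential curve. Let $H$ be $M$ cut along $F$, and let $R_\pm$ be the two copies of $F$. Call $F$ *good* if the following conditions hold.

(i) The restrictions $H^1(H;\mathbb Q)\to H^1(R_\pm;\mathbb Q)$ are isomorphisms.

(ii) For each $\xi\in H^1(H;\mathbb Q)$ outside finitely many hyperplanes, there is a nonsingular flow on $H$ with two properties. It enters through $R_-$, leaves through $R_+$, and is tangent to the rest of $\partial H$. Along every orbit segment of duration $T$,
$$\int\xi\ge cT-C,\qquad\text{with }c>0.\tag{20}$$

In (20), $\xi$ is represented by any closed 1-form. A fiber of a fibration is good, by means of the product flow.

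**Proposition 5.1.** *If $M$ contains a good surface, then the inequality of Theorem D holds for $M$.*

*Proof.* Choose a pants decomposition $\mathcal P$ of $F$ whose curves are nonzero in $H_1(F;\mathbb Q)$. It is empty if $F$ is a disc, an annulus or a pair of pants.

Let $H_k$ be a chain of $k$ copies of $H$. Double it along its two ends, and drill out $\mathcal P$ from both doubling surfaces. Call the result $M_k$. It has nonempty toroidal boundary. We prove three statements about it.

**(a) $M_k$ fibers.** By (i) and Mayer–Vietoris, $H^1(H_k;\mathbb Q)$ restricts isomorphically to each copy of $H$ and to each end. Choose an integral class $\xi$ that is nonzero on both copies of every curve of $\mathcal P$, and such that $\pm\xi$ satisfy (ii) on every copy of $H$. Pull $\xi$ back to $M_k$ by the folding map.

On the first half of $M_k$, use the flows for $\xi$. On the mirror half, use the reversed flows for $-\xi$.

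On a collar of a doubling surface, use the vertical flow away from $\mathcal P$. Near a curve of $\mathcal P$, the collar is $S^1\times(\text{square}\setminus\text{disc})$. On the second factor, take a vector field tangent to the inner circle that increases height except at two zeros on that circle. Near the circle, add a rotation of $S^1$ in the direction where $\xi>0$. This flow is nonsingular and satisfies (20).

The flows glue to a flow on $M_k$ tangent to the boundary. Let $\psi$ be the class dual to the union of the surfaces between consecutive pieces, cooriented by the flow. On an orbit segment of duration $T$ that crosses $r$ of these surfaces,
$$\int(\xi+n\psi)\ge cT-C(r+1)+n(r-C).$$
For large $n$, this is positive on all sufficiently long segments.

Average a closed form representing $\xi+n\psi$ along the flow for a long time, as in the cross-section criterion of Schwartzman and Fried. The result is a closed form with integral periods that is positive on the flow. It defines a fibration of $M_k$ over the circle.

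**(b) $\operatorname{Vol}(M_k)\le2k\operatorname{Vol}(M)+o(k)$.** Let $z_0$ be the fundamental cycle of a triangulation of $M$ in which $F$ is a subcomplex. Then $M_k$ has a fundamental cycle consisting of $2k$ lifts of $z_0$ and $O(1)$ other simplices.

Let $z$ be any relative fundamental cycle of $M$. In the infinite cyclic cover, with deck transformation $\tau$, suitable lifts satisfy $z_0=z+\partial z'+(1-\tau)e$ as relative chains. Sum this identity over all but $O(1)$ of the translates in each half of $M_k$. We get $\|M_k\|\le2k|z|_1+O(1)$. Now let $|z|_1\to\|M\|$.

**(c) $\|RT_N(M)\|^{2k}\le N^{Ck}\|RT_N(M_k)\|$.** The coordinates of $RT_N(M)$ are, up to phases, the traces of the operators $B_c$ that $H$ defines on the space of $F$ with boundary colors $c$.

Normalize the basis associated with $\mathcal P$ so that its vectors have Hermitian square $\pm1$. Let $\Pi_i$ be the projectors onto these vectors. The mirror image of $H_k$ gives the adjoint $(B_c^k)^\dagger$, and
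$$|(B_c^k)_{ij}|^2=\big|\operatorname{Tr}\big(\Pi_iB_c^k\Pi_j(B_c^k)^\dagger\big)\big|.$$

The projector onto the color $e$ along one curve is obtained by coloring that curve with $S_{0e}\sum_{e'}\overline{S_{ee'}}\,e'$, where $(S_{ee'})$ is the unitary $S$-matrix. This vector has norm at most $1$. So the displayed trace is the pairing of $RT_N(M_k)$ with a vector of norm at most $1$. Hence
$$\operatorname{sr}(B_c)^{2k}\le N^C\|RT_N(M_k)\|,$$
which gives (c).

By (a), (c) and Corollary 4.3,
$$\limsup\frac{2\pi}{t}\log\|RT_N(M)\|\le\frac{\operatorname{Vol}(M_k)}{2k}.$$
Let $k\to\infty$ and use (b). ∎

**Proposition 5.2.** *A non-split alternating link has a good Seifert surface.*

*Proof.* Seifert's algorithm on a reduced alternating diagram gives a connected taut surface $F$. Its complement $H$ is a taut sutured manifold, with $H_2(H)=0$ and $H_1(H)$ free. We use the following results on sutured Floer homology.

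* The group $SFH(H)$ is free and supported in one parity. It is $0$ or $\mathbb Z$ in each $\mathrm{Spin}^c$ structure. Its total Euler characteristic vanishes if $H_1(H,R_-)$ is infinite [FJR].
* A taut balanced sutured manifold has $SFH\ne0$, and it is a product if $SFH\cong\mathbb Z$ [J08].
* Since $H$ is taut and $H_2(H)=0$, each nonzero class in $H_2(H,\partial H)$ is represented by a groomed surface that gives a taut decomposition. The $SFH$ of the resulting manifold is the part of $SFH(H)$ on which the class is extremal [J10, §4]; see also [Al].

The first two results show that $H_1(H,R_-)$ is finite. Since $\chi(H,R_-)=0$, all rational homology of $(H,R_-)$ vanishes. By duality, the same holds for $(H,R_+)$. This proves (i).

Outside finitely many hyperplanes, $\xi$ separates the points of the support of $SFH(H)$. We may assume that $\xi$ is integral. Decomposing along a groomed surface $F'$ dual to $\xi$, as above, gives $SFH\cong\mathbb Z$, and hence a product.

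Regluing the product flow gives a flow on $H$ that is positively transverse to $F'$ and has the required boundary behavior. Each orbit leaves $H$ or meets $F'$ within a bounded time. This gives (20). ∎

*Proof of Theorem D.* Fibered manifolds with boundary are covered by Corollary 4.3. For sphere and torus bundles, the TQFT representation is unitary, so the invariants grow at most polynomially. All other closed fibered manifolds contain a good surface, and so do all non-split alternating link exteriors. Proposition 5.1 applies to them. ∎

## 6. The Kashaev invariant

*Proof of Theorem A.* The Kashaev invariant of a split link vanishes. So we may assume that Theorem D applies to the exterior $M$ of $L$.

Let $J_n\in\mathbb Z[q^{\pm1}]$ be the colored Jones polynomial of $L$ for the $n$-dimensional color, in the variable $q=A^2$, normalized to be $1$ on the unknot. Put
$$g_n(w)=J_n\big(e^{\pi i/(n+w)}\big).$$
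By [MM], $|\langle L\rangle_n|=|g_n(0)|$.

The $R$-matrix state sum shows that $J_n$ has degree $O(n^2)$ and that its coefficients have $\ell^1$-norm $e^{O(n)}$ [GL]. Hence there is a constant $C_L$, depending only on $L$, such that
$$|g_n(w)|\le e^{C_Ln}\qquad(|w|\le n/2).\tag{21}$$

Fix $0<\delta\le\frac18$, and choose a power of two $a\ge4$ with $a\delta>C_L$. As interpolation nodes take
$$w_j=\pm\frac1a,\ \pm\frac3a,\ \dots,\ \pm\frac{2r-1}a,\qquad r=\lfloor a\delta n/2\rfloor.$$

At each node, $t=n+w_j$ has the form $N/a$ with $N$ odd. So Theorem D applies, with $b=a/2$. The colored Kauffman bracket of $L$ is a coordinate of $RT_N(M)$ times a factor of polynomial size. Here the odd colors are identified, up to sign, with even ones by $c\leftrightarrow N-2-c$.

To obtain $J_n$ from the bracket, we divide by a quantum integer of modulus
$$\frac{|\sin(\pi w_j/t)|}{\sin(\pi/t)}\ge\frac1{2a}.$$
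Since $t\le(1+\delta)n$, we get
$$\max_j|g_n(w_j)|\le e^{(1+\delta)n\operatorname{Vol}(M)/2\pi+o(n)}.\tag{22}$$

The Lagrange interpolation weight at $0$ of the node $\pm(2j-1)/a$ has modulus
$$\frac{((2r-1)!!)^2}{(2j-1)\,2^{2r-1}(r+j-1)!\,(r-j)!}\le\frac{((2r-1)!!)^2}{(2r)!!\,(2r-2)!!}\le1.$$
By Hermite's formula and (21), the interpolation error at $0$ has modulus
$$\left|\frac1{2\pi i}\oint_{|w|=n/2}g_n(w)\prod_j\frac{w_j}{w_j-w}\,\frac{dw}w\right|\le e^{C_Ln}3^{-2r},$$
which tends to $0$. Hence $|g_n(0)|\le2r\max_j|g_n(w_j)|+o(1)$. Use (22), and let $\delta\to0$. ∎
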